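\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\title[Bilinear restriction estimates]{Sharp bilinear restriction estimates for arbitrary surfaces in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\R{\mathbb{R}}
\def\mc{\mathcal}
\def\vp{\varphi}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\begin{abstract}
We determine, up to the endpoint, all $p<2$ for which the bilinear $L^2\times L^2\to L^p$ extension estimate holds for a given pair of smooth surfaces in $\R^3$. No curvature is assumed. The critical exponent is $2-2/(\kappa+2)$, where $\kappa$ is an order of contact.
\end{abstract}
\maketitle

\section{Introduction}

Let $S_1,S_2$ be smooth hypersurfaces in $\R^d$, $d\ge3$, without boundary and not necessarily compact. Let $\sigma_1,\sigma_2$ be their surface measures, and put
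\[
E_if(x)=\int_{S_i}f(\xi)e(x\cdot\xi)\,d\sigma_i(\xi),\qquad e(t)=e^{2\pi it}.
\]
The bilinear restriction problem for $L^2$ data asks for which $p$ one has
\begin{equation}\label{bil}
\|E_1f_1\cdot E_2f_2\|_{L^p(\R^d)}\le C\|f_1\|_{L^2(S_1)}\|f_2\|_{L^2(S_2)}.
\end{equation}
Here $f_i$ is supported in an arbitrary compact subset of $S_i$, and $C$ may depend on these subsets. If the hypersurfaces are transversal, then \eqref{bil} holds for $p\ge2$ by Plancherel's theorem. Any estimate with $p<2$ has to use curvature.

For transversal pieces of the cone or of the paraboloid, Klainerman and Machedon conjectured the range $p\ge(d+2)/d$; see \cite{FK}. After work of Bourgain \cite{Bou} and of Tao, Vargas and Vega \cite{TVV}, the open range was obtained by Wolff \cite{Wol} for the cone and by Tao \cite{Tao03} for the paraboloid. Lee \cite{Lee} and Vargas \cite{Var} treated curvatures of different signs. They found that transversality and non-vanishing Gaussian curvature are then not enough: two pieces of the hyperbolic paraboloid in $\R^3$ which meet the same ruling admit no estimate below $L^2$. Lee and Vargas \cite{LV} and Bejenaru \cite{Bej} reached the range $p>(d+2)/d$ for general hypersurfaces under a nondegeneracy condition. In $\R^3$ this condition says that a direction tangent to both surfaces is never asymptotic for either of them. For the endpoint in the nondegenerate case, see Tao \cite{Tao01}, J.~Lee \cite{JLee} and Temur \cite{Tem}.

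Much less is known when the condition fails. Stovall \cite{Sto}, Buschenhenke, M\"uller and Vargas \cite{BMV}, Candy \cite{Can}, and Bejenaru and Chan \cite{BC} allow the relevant curvatures to be small and track the dependence on their size, but they work on pieces where these curvatures do not vanish. For the linear $L^2$ problem in $\R^3$, the sharp exponent was found by Ikromov and M\"uller \cite{IM} for a large class of surfaces of finite type, including the analytic ones. To our knowledge, the bilinear problem has had no such answer, even for surfaces with non-vanishing Gaussian curvature.

In this paper we give the answer for every pair of smooth surfaces in $\R^3$, apart from the endpoint. It depends on one integer, which we now define in all dimensions.

Call $(a_1,a_2)\in S_1\times S_2$ a \emph{transversal pair} if $T_{a_1}S_1\neq T_{a_2}S_2$. For such a pair, choose linear coordinates $\xi=(\xi_1,\xi_2,\xi')\in\R\times\R\times\R^{d-2}$ with $T_{a_i}S_i=\{\xi_i=0\}$. Near the origin,
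\begin{equation}\label{graphs}
S_1-a_1=\{\xi_1=\vp_1(\xi_2,\xi')\},\qquad S_2-a_2=\{\xi_2=\vp_2(\xi_1,\xi')\},
\end{equation}
where $\vp_i=\vp_i(u,w)$ and its gradient vanish at $0$. Let
\[
k_i:=\min\{|\beta|:\partial_w^\beta\vp_i(0)\ne0\},\qquad k:=\min(k_1,k_2),
\]
with $\min\emptyset=\infty$. Thus $k_i\ge2$ is the order of contact of $S_i$ with $a_i+W$, where $W=T_{a_1}S_1\cap T_{a_2}S_2$. If $k<\infty$, give $u$ the weight $k$ and $w$ the weight $1$, and set
\begin{equation}\label{defkappa}
n_i:=\min\{kj+|\beta|:\partial_u^j\partial_w^\beta\vp_i(0)\ne0\},\qquad \kappa(a_1,a_2):=n_1+n_2 .
\end{equation}
If $k=\infty$, or if the pair is not transversal, set $\kappa(a_1,a_2):=\infty$. Since $\vp_i$ has no linear terms,
\begin{equation}\label{ni}
n_i\ge k,\text{ with equality if and only if }k_i=k.
\end{equation}
These numbers do not depend on the coordinates. Indeed, another admissible choice changes the parameters on $S_i$ by $(u,w)\mapsto(cu,Aw+ub+\vp_i(u,w)b')$ and multiplies $\vp_i$ by a constant, and this preserves weighted orders of vanishing.

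\begin{thm}\label{main}
Let $S_1,S_2$ be smooth surfaces in $\R^3$, and put
\[
\kappa_*:=\sup_{S_1\times S_2}\kappa\in\{4,5,6,\dots\}\cup\{\infty\},\qquad p_*:=2-\frac{2}{\kappa_*+2}.
\]
Let $1\le p<2$. Then \eqref{bil} holds if $p>p_*$ and fails if $p<p_*$.
\end{thm}

The nondegenerate case is exactly $\kappa_*=4$, where $p_*=5/3$. Every other value occurs. For instance, $\vp_1=\xi_2^j\xi_3^l$ and $\vp_2=\xi_3^2$, with $j+l\ge2$, give $\kappa=2j+l+2$ at the origin. The next critical exponents are $12/7$, $7/4$ and $16/9$. We do not decide what happens at $p=p_*$, except that the loss there is at most $R^\epsilon$ on balls of radius $R$. In fact, we find the growth rate of the local estimate for all $1\le p\le 2$.

\begin{thm}\label{local}
Let $d=3$, $\kappa=\kappa(a_1,a_2)<\infty$ and $n=\max(n_1,n_2)$. For $1\le p\le2$ put
\begin{equation}\label{gamma}
\theta:=\frac1p-\frac12,\qquad
\gamma:=\max\Big\{0,\ \frac1n\Big(\kappa\theta-\frac1{p'}\Big),\ 2\theta-\frac1{kp'}\Big\}.
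\end{equation}
Let $f_i$ be supported in a sufficiently small fixed neighborhood of $a_i$, and replace $L^p(\R^3)$ in \eqref{bil} by $L^p(B_R)$, $R\ge1$. Then the best constant lies between $cR^{\gamma}$ and $C_\epsilon R^{\gamma+\epsilon}$ for every $\epsilon>0$.
\end{thm}

In higher dimensions we do not obtain the sharp exponent, but we do decide when there is any gain over $L^2$.

\begin{thm}\label{higher}
Let $d\ge3$ and let $(a_1,a_2)$ be a transversal pair. Then \eqref{bil} holds for some $p<2$ on some neighborhoods of $a_1$ and $a_2$ if and only if $\kappa(a_1,a_2)<\infty$.
\end{thm}

For real analytic hypersurfaces this leaves just two obstructions: either some $S_i$ coincides near $a_i$ with a hyperplane, or both $S_i$ contain a neighborhood of $a_i$ in $a_i+W$. We also record two consequences of Theorem \ref{main}. The case $\alpha=1/2$ of the second concerns linear water waves.

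\begin{cor}\label{cor}
\emph{(i)} Let $(a_1,a_2)$ be a transversal pair in $\R^3$ at which both Gaussian curvatures are nonzero. Then $\kappa=2k$ if $k_1=k_2$, and $\kappa=2k+1$ otherwise.

\emph{(ii)} Let $0<\alpha<1$, and let $\widehat{f_1},\widehat{f_2}$ be supported in disjoint compact sets $K_1,K_2\subset\R^2\setminus\{0\}$. Then for every $p>7/4$,
\[
\big\|e^{it|D|^\alpha}f_1\cdot e^{it|D|^\alpha}f_2\big\|_{L^p(\R^{2+1})}\le C_{\alpha,p,K_1,K_2}\|f_1\|_2\|f_2\|_2 .
\]
For suitable $K_1,K_2$ this fails for every $p<7/4$.
\end{cor}

Here is why the degenerate case resists the usual approach. One would like to decompose $S_1\times S_2$ according to the size of the two curvatures in the direction $W$, and to rescale each piece. But $W$ depends on both points, so the degenerate set is in general a hypersurface in $S_1\times S_2$ with no product structure. A cap of $S_1$ then belongs to many pieces, and for $p<2$ there is too little orthogonality to sum them without loss.

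We make no such decomposition, and we use no wave packets. We thicken $S_1$ and $S_2$ by two different amounts $1/L_1$ and $1/L_2$, and estimate how the best constant changes when one $L_i$ is doubled. As in Tomas's argument \cite{Tom}, this is done by a $TT^*$ identity and interpolation. The main point is the $L^2$ bound. An exchange of variables (Lemma \ref{exchange}) reduces it to the smoothing of the Radon transforms on $S_2$ defined by
\[
\zeta\pm\eta\pm\eta'\in S_1,\qquad \eta,\eta'\in S_2,
\]
where $\zeta$ is a parameter. This step takes the place of the tube counting in \cite{Wol,Tao03}. For a given choice of signs the transform may have no smoothing at all. However, the signs are at our disposal, and Lemma \ref{signs} shows that some choice always gains $1/n_1$ derivatives, up to an $\epsilon$. Doubling along the path $(L_1,L_2)=(2^{jn_1},2^{jn_2})$ then gives exactly the exponent of a Knapp example.

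Sobolev estimates for planar Radon transforms of finite type are due to Seeger \cite{See93,See98}; for the closely related oscillatory integral operators see Phong and Stein \cite{PS} and Phong, Stein and Sturm \cite{PSS}. We need such an estimate to be uniform in $\zeta$, and so we include a proof (Theorem \ref{radon}).

\medskip
{\bf Notation.} We write $A\lesssim B$ or $A=O(B)$ if $|A|\le CB$, where $C$ may depend on the surfaces, the cutoff functions, $p$ and $\epsilon$. We write $A\simeq B$ if $A\lesssim B\lesssim A$. We put $F^\vee(x)=\int F(\xi)e(x\cdot\xi)\,d\xi$. For a polynomial $q$, the largest absolute value of a coefficient is $\|q\|$. The letter $\theta$ always denotes $1/p-1/2$. Note that
\begin{equation}\label{range}
p>2-\frac2{\kappa+2}\iff \kappa\theta<\frac1{p'}.
\end{equation}

\section{Reduction to small patches}

Fix a transversal pair and the coordinates \eqref{graphs}. Up to modulations, bounded densities and a linear change of $x$, the two extension operators are
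\begin{align*}
\mc E_1f(x)&=\int f(u,w)\,e\big(x_1\vp_1(u,w)+x_2u+x'\cdot w\big)\,du\,dw,\\
\mc E_2f(x)&=\int f(u,w)\,e\big(x_1u+x_2\vp_2(u,w)+x'\cdot w\big)\,du\,dw.
\end{align*}
All our positive results come from the following theorem.

\begin{thm}\label{patch}
Let $d\ge3$ and $\kappa=\kappa(a_1,a_2)<\infty$. There is a neighborhood $U$ of $0\in\R^{d-1}$ such that the following holds for $1\le p\le2$ and all $f_1,f_2$ supported in $U$. If $\kappa\theta<1/p'$, then
\begin{equation}\label{patchglobal}
\|\mc E_1f_1\cdot\mc E_2f_2\|_{L^p(\R^d)}\lesssim\|f_1\|_2\|f_2\|_2.
\end{equation}
Moreover, with $\gamma$ as in \eqref{gamma}, for every $\epsilon>0$ and $R\ge1$,
\begin{equation}\label{patchlocal}
\|\mc E_1f_1\cdot\mc E_2f_2\|_{L^p(B_R)}\lesssim R^{\gamma+\epsilon}\|f_1\|_2\|f_2\|_2.
\end{equation}
\end{thm}

\begin{proof}[Proof of Theorems \ref{main}, \ref{local} and \ref{higher} assuming Theorem \ref{patch}]
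Suppose that $p_*<p<2$. By \eqref{range} and \eqref{patchglobal}, every point of $S_1\times S_2$ has a product neighborhood on which \eqref{bil} holds. Given compact subsets of $S_1$ and $S_2$, we split them into finitely many pieces so small that each product of two pieces lies in one such neighborhood. This proves the positive part of Theorem \ref{main}. The positive parts of the other two theorems are contained in Theorem \ref{patch}.

For the negative parts we use Knapp examples. Let $\delta_1,\delta_2,\ell$ be small numbers such that
\begin{equation}\label{knappcond}
|\vp_1|\lesssim\delta_1\text{ on }\{|u|\le\delta_2,\,|w|\le\ell\},\qquad
|\vp_2|\lesssim\delta_2\text{ on }\{|u|\le\delta_1,\,|w|\le\ell\}.
\end{equation}
Let $f_1,f_2$ be the characteristic functions of these two sets. For a small constant $c$ we have $|\mc E_if_i|\gtrsim\|f_i\|_1$ on the box
\[
\Pi=\{|x_1|\le c/\delta_1,\ |x_2|\le c/\delta_2,\ |x'|\le c/\ell\}.
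\]
Hence
\begin{equation}\label{knapp}
\frac{\|\mc E_1f_1\cdot\mc E_2f_2\|_{L^p(\Pi)}}{\|f_1\|_2\|f_2\|_2}\gtrsim(\delta_1\delta_2)^{-\theta}\ell^{(d-2)/p'}.
\end{equation}

Suppose first that $\kappa<\infty$ and $d=3$. By \eqref{defkappa} and \eqref{ni}, condition \eqref{knappcond} holds with $\delta_i=\ell^{n_i}$. The right side of \eqref{knapp} is then $\ell^{1/p'-\kappa\theta}$, which is unbounded as $\ell\to0$ if $p<2-2/(\kappa+2)$. The choice $\ell=R^{-1/n}$ gives the second exponent in \eqref{gamma}. The third comes from $\delta_1=\delta_2=R^{-1}$ and $\ell=R^{-1/k}$, and the first is trivial.

Suppose next that the pair is transversal and $\kappa=\infty$, in any dimension. Let $N$ be large. If $k=\infty$, then $|\vp_i|\lesssim|u|+|w|^N$, and we take $\delta_1=\delta_2=\ell^N$. Otherwise, say, $n_1=\infty$ and $n_2=k$, and we take $\delta_1=\ell^N$ and $\delta_2=\ell^k$. In both cases \eqref{knapp} is unbounded for a given $p<2$ once $N$ is large enough.

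Finally, suppose that $d=3$ and the tangent planes are parallel. Testing \eqref{bil} on caps of radius $\ell$ around $a_1$ and $a_2$ gives $\ell^{2-4/p}\lesssim1$, so $p\ge2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(i) The case $k_1=k_2$ follows from \eqref{ni}. If $k_1>k_2$, then $\partial_w^2\vp_1(0)=0$. The curvature assumption forces $\partial_u\partial_w\vp_1(0)\neq0$, and so $n_1=k+1$.

(ii) The function $|\xi|^\alpha$ has injective gradient and non-singular Hessian on $\R^2\setminus\{0\}$, so (i) applies to every pair of distinct points of its graph. For unit vectors $\xi,b$ with $\xi\cdot b=c$, the coefficient of $s^2$ in $|\xi+sb|^\alpha$ is $\frac\alpha2(1-(2-\alpha)c^2)$. When it vanishes, the coefficient of $s^3$ is $\alpha(\alpha-1)c/3\ne0$. By homogeneity, $k_1,k_2\le3$ for every pair, and so $\kappa\le6$. Theorem \ref{main} gives the range $7/4<p<2$, and larger $p$ follow from the trivial $L^\infty$ bound. Now take $c=(2-\alpha)^{-1/2}$. The vector $(1,0,\alpha c)$ is tangent to the graph over both points $(c,\pm\sqrt{1-c^2})$. For this pair $k_1=k_2=3$ and $\kappa=6$.
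\end{proof}

From now on we fix a pair with $\kappa<\infty$.

\section{Mixed monomials and bad squares}

This section contains two lemmas on polynomials. The first identifies the type of our Radon transforms. The second is used in Section \ref{secradon} to estimate them.

\subsection{Mixed monomials}
A monomial $s^it^j$ is \emph{mixed} if $i,j\ge1$. We call a homogeneous polynomial $Q(s,t)$ \emph{balanced} if, for some $i,j\ge1$, both $s^it^j$ and $s^jt^i$ occur in $Q$. The case $i=j$ is allowed.

Let $P_i(u,w)$ be the sum of the terms of weight $n_i$ in the Taylor series of $\vp_i$. We write $w=(s,\tilde w)\in\R\times\R^{d-3}$; there is no $\tilde w$ if $d=3$. After a generic rotation of $w$, neither $P_1$ nor $P_2$ vanishes identically on $\{\tilde w=0\}$. Put $\phi_i(u,s):=\vp_i(u,(s,0))$.

\begin{lem}\label{signs}
There are signs $\nu,\nu'\in\{\pm1\}$ and a balanced polynomial $Q$ of degree $n_1$ such that
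\begin{equation}\label{Qexp}
\phi_1\big(-\nu\phi_2(0,s)-\nu'\phi_2(0,t),\,-\nu s-\nu't\big)=Q(s,t)+O(|(s,t)|^{n_1+1}).
\end{equation}
The same holds with the indices $1$ and $2$ exchanged.
\end{lem}

\begin{proof}
Write $\phi_2(0,s)=cs^k+O(s^{k+1})$ and $P(X,Y):=P_1(cX,(Y,0))$. For any signs, \eqref{Qexp} holds with
\[
Q(s,t)=P(-\nu s^k-\nu't^k,\,-\nu s-\nu't).
\]
If $n_1=k$, then $P$ is a nonzero multiple of $Y^k$, and we take $\nu=\nu'$. So let $n_1>k$. Then $n_2=k$, so $P_2$ depends only on $w$, and $c\ne0$. Hence $P$ is a nonzero polynomial without constant or linear terms.

Since $k\ge2$, the maps $(s,t)\mapsto(s^k+t^k,s+t)$ and $(s,t)\mapsto(s^k-t^k,s-t)$ have Jacobians which are not identically zero. A polynomial is therefore determined by its composition with either of them.

The two choices with $\nu=\nu'$ give the nonzero symmetric polynomials
\[
Q_\pm(s,t)=P\big(\pm(s^k+t^k),\pm(s+t)\big).
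\]
If one of them contains a mixed monomial, it is balanced and we are done. Otherwise both are nonzero multiples of $s^{n_1}+t^{n_1}$. It follows that $P(-X,-Y)=\lambda P(X,Y)$ for some $\lambda\ne0$. In this case we take $\nu=-1$ and $\nu'=1$, so that
\[
Q(s,t)=P(s^k-t^k,s-t),\qquad Q(t,s)=\lambda Q(s,t).
\]
This $Q$ is nonzero. It is divisible by $(s-t)^2$, because $P$ has no constant or linear terms. No nonzero polynomial $as^{n_1}+bt^{n_1}$ is divisible by $(s-t)^2$. So $Q$ contains a mixed monomial, and the identity $Q(t,s)=\lambda Q(s,t)$ shows that it is balanced.
\end{proof}

\subsection{Bad squares}
Divide $[-\frac12,\frac12]^2$ into a grid of $K^2$ congruent closed squares.

\begin{lem}\label{squares}
For all integers $D,K\ge1$ there are constants $C_D$ and $c_{D,K}>0$, the first independent of $K$, with the following property. Let $H$ be a real polynomial in two variables with $\deg H\le D$ and $\|H\|\ge1$. Then the squares can be divided into three classes $\mc G,\mc B_1,\mc B_2$ so that
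\begin{enumerate}
\item $|H|\ge c_{D,K}$ on every square of $\mc G$;
\item every column contains at most $C_D$ squares of $\mc B_1$;
\item every row contains at most $C_D$ squares of $\mc B_2$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $\|H\|=1$. Let $Z$ be the zero set of $H$, and let $\mc G$ consist of the squares which miss $Z$. Every other square is of at least one of the following kinds.

It may contain a connected component of $Z$ in its interior. There are $O(D^2)$ components \cite{Mil}, and we put these squares in $\mc B_1$.

It may have a vertical edge which meets $Z$ and lies on a line not contained in $Z$. Such a line meets $Z$ in at most $D$ points, so each column has at most $4D$ of these squares. It may also have a horizontal edge on a line contained in $Z$. There are at most $D$ such lines, so each column has at most $2D$ of these squares. We put both kinds in $\mc B_1$.

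The remaining squares are of one of the last two kinds with the directions exchanged, and we put them in $\mc B_2$.

This proves the lemma with a constant in (1) depending on $H$. The same division works, with half that constant, for all polynomials close to $H$. Since the set $\{\deg H\le D,\ \|H\|=1\}$ is compact, the constant can be chosen uniformly.
\end{proof}

\section{Basic setup: Thickened surfaces and Radon transforms}

In this section we deduce Theorem \ref{patch} from the following estimate.

\begin{thm}\label{radon}
Let $\rho(z;u,s,v,t)$ be a real smooth function near the origin of $\R^N\times\R^4$, with $\partial_u\rho(0)\ne0$ and $\partial_v\rho(0)\neq0$. Suppose that
\[
\rho(0;0,s,0,t)=Q(s,t)+O(|(s,t)|^{n+1}),
\]
where $Q$ is a balanced polynomial of degree $n\ge2$. Then the origin has a neighborhood $\Omega$ with the following property. Let $b\in C_c^\infty(\Omega)$, and let $\psi$ satisfy $\widehat\psi\in C_c^\infty(\R)$ and $\widehat\psi(0)=0$. Define
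\[
Tf(u,s)=\iint L\psi\big(L\rho(z;u,s,v,t)\big)\,b(z;u,s,v,t)f(v,t)\,dv\,dt.
\]
Then $\|T\|_{L^2\to L^2}\le C_\epsilon L^{-1/n+\epsilon}$ for all $\epsilon>0$ and $L\ge1$, uniformly in $z$.
\end{thm}

\subsection{Thickened surfaces}
Fix $\omega\ge0$ on $\R$ with $\widehat\omega\in C_c^\infty$ and $\int\omega=1$. Fix a smooth function $0\le\chi\le1$ on $\R^{d-1}$, supported in the ball of radius $r$ about $0$ and equal to $1$ on a neighborhood $U$ of $0$. The small number $r$ is chosen in Lemma \ref{apply}. For $L\ge1$ define
\begin{align*}
\mu_1^L(\xi)&:=L\,\omega\big(L(\xi_1-\vp_1(\xi_2,\xi'))\big)\chi(\xi_2,\xi'),\\
\mu_2^L(\xi)&:=L\,\omega\big(L(\xi_2-\vp_2(\xi_1,\xi'))\big)\chi(\xi_1,\xi').
\end{align*}
We identify these functions with the corresponding measures. They have bounded mass, and they are bounded pointwise by $O(L)$. By the Cauchy--Schwarz inequality and Plancherel's theorem,
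\begin{equation}\label{trivial}
\|(f\mu_i^L)^\vee\|_\infty\lesssim\|f\|_{L^2(\mu_i^L)},\qquad
\|(f\mu_i^L)^\vee\|_2\lesssim L^{1/2}\|f\|_{L^2(\mu_i^L)}.
\end{equation}
Fix $1\le p\le2$, and let $A(L_1,L_2)$ be the best constant in
\[
\big\|(f\mu_1^{L_1})^\vee(g\mu_2^{L_2})^\vee\big\|_{p}\le A(L_1,L_2)\|f\|_{L^2(\mu_1^{L_1})}\|g\|_{L^2(\mu_2^{L_2})}.
\]
It is finite by \eqref{trivial}, and $A(1,1)\lesssim1$.

\begin{prop}\label{doubling}
For all $L_1,L_2\ge1$ and $\epsilon>0$,
\begin{align}
A(2L_1,L_2)^2&\le A(L_1,L_2)^2+C_\epsilon L_1^{-\frac{2}{n_1p'}+\epsilon}(L_1L_2)^{2\theta},\label{double1}\\
A(L_1,2L_2)^2&\le A(L_1,L_2)^2+C_\epsilon L_2^{-\frac{2}{n_2p'}+\epsilon}(L_1L_2)^{2\theta}.\label{double2}
\end{align}
\end{prop}

\begin{proof}[Proof of Theorem \ref{patch} assuming Proposition \ref{doubling}]
Regard a function $f_i$ supported in $U$ as a function on $\R^d$ which is independent of $\xi_i$. Then
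\begin{equation}\label{limit}
(f_i\mu_i^L)^\vee(x)=\omega^\vee(x_i/L)\,\mc E_if_i(x),\qquad\|f_i\|_{L^2(\mu_i^L)}=\|f_i\|_2 .
\end{equation}
Put $A_j:=A(2^{jn_1},2^{jn_2})$. We pass from $A_j$ to $A_{j+1}$ by $\kappa$ doublings, throughout which $L_i\simeq2^{jn_i}$. After renaming $\epsilon$, this gives
\begin{equation}\label{path}
A_{j+1}^2\le A_j^2+C_\epsilon2^{2j(\kappa\theta-1/p')+j\epsilon}.
\end{equation}
If $\kappa\theta<1/p'$ and $\epsilon$ is small, the increments are summable, and $\sup_jA_j<\infty$. Since $\omega^\vee(0)=1$, \eqref{patchglobal} follows from \eqref{limit} and Fatou's lemma.

For \eqref{patchlocal} we may assume that $n_1=n$ and $n_2=k$, and that the ball is centered at the origin. By \eqref{limit} it suffices to show $A(R,R)\lesssim R^{\gamma+\epsilon}$ for $R=2^{Jn}$. Summing \eqref{path} gives $A(R,R^{k/n})^2\lesssim R^{2\gamma+\epsilon}$. We now keep $L_1=R$ and double $L_2$ from $R^{k/n}$ to $R$. There are $O(\log R)$ steps, and by \eqref{double2} each adds at most a constant times
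\[
R^\epsilon\cdot L_2^{-\frac2{kp'}}(RL_2)^{2\theta}.
\]
The factor after $R^\epsilon$ is monotone in $L_2$. At the two ends of the range it equals $R^{2(\kappa\theta-1/p')/n}$ and $R^{2(2\theta-1/(kp'))}$. Both are at most $R^{2\gamma}$.
\end{proof}

\subsection{Proof of Proposition \ref{doubling}}
By symmetry we only prove \eqref{double1}. Write $\mu:=\mu_2^{L_2}$ and
\[
m(\xi):=\mu_1^{2L_1}(\xi)-\mu_1^{L_1}(\xi)=L_1\psi\big(L_1(\xi_1-\vp_1(\xi_2,\xi'))\big)\chi(\xi_2,\xi'),
\]
where $\psi(\tau)=2\omega(2\tau)-\omega(\tau)$. Note that $\widehat\psi\in C_c^\infty$ and $\widehat\psi(0)=0$.

Let $\|g\|_{L^2(\mu)}=1$ and $V:=(g\mu)^\vee$. For bounded compactly supported $h$ we have
\[
\int h\,(f\mu_1^L)^\vee\,V\,dx=\int f\,(hV)^\vee\,d\mu_1^L.
\]
Hence, by duality,
\[
A(L,L_2)^2=\sup_{g}\ \sup_{\|h\|_{p'}\le1}\int|(hV)^\vee|^2\,d\mu_1^L .
\]
Define the sesquilinear form
\[
\Lambda(h,h'):=\int(hV)^\vee(\xi)\,\overline{(h'V)^\vee(\xi)}\,m(\xi)\,d\xi.
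\]
Then
\begin{equation}\label{increment}
A(2L_1,L_2)^2\le A(L_1,L_2)^2+\sup_g\ \sup_{\|h\|_{p'}\le1}|\Lambda(h,h)|.
\end{equation}
Since $|m|\lesssim L_1$, Plancherel's theorem and \eqref{trivial} give
\begin{equation}\label{Linfty}
|\Lambda(h,h')|\lesssim L_1\|hV\|_2\|h'V\|_2\lesssim L_1L_2\|h\|_\infty\|h'\|_\infty.
\end{equation}
We will prove that
\begin{equation}\label{Ltwo}
|\Lambda(h,h')|\lesssim L_1^{-1/n_1+\epsilon}\|h\|_2\|h'\|_2 .
\end{equation}
We interpolate \eqref{Ltwo} and \eqref{Linfty}, with weights $2/p'$ and $2\theta$ respectively, and insert the result in \eqref{increment}. This gives \eqref{double1}.

It remains to prove \eqref{Ltwo}, which is a consequence of the next two lemmas. For signs $\nu,\nu'$ and $\zeta\in\R^d$, let $M_{\nu,\nu'}(\zeta)$ be the norm on $L^2(\mu)$ of the integral operator with kernel
\[
(\eta,\eta')\mapsto m(\zeta-\nu\eta-\nu'\eta').
\]

\begin{lem}\label{exchange}
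For every choice of $\nu,\nu'\in\{\pm1\}$,
\[
|\Lambda(h,h')|\le\sup_\zeta M_{\nu,\nu'}(\zeta)\ \|h\|_2\|h'\|_2.
\]
\end{lem}

\begin{proof}
Put $g_{1}=g$, $g_{-1}=\bar g$, $V_1=V$ and $V_{-1}=\bar V$. Then
\[
V_\nu(x)=\int e(\nu x\cdot\eta)g_\nu(\eta)\,d\mu(\eta).
\]
Since $|V_\nu|=|V|$, we can write $hV=\tilde hV_\nu$ and $h'V=\tilde h'V_{\nu'}$, where $|\tilde h|=|h|$ and $|\tilde h'|=|h'|$. Let $H=\tilde h^\vee$ and $H'=(\tilde h')^\vee$. Then
\[
\Lambda(h,h')=\iiint m(\xi)H(\xi+\nu\eta)\,\overline{H'(\xi+\nu'\eta')}\,g_\nu(\eta)\,\overline{g_{\nu'}(\eta')}\,d\xi\,d\mu(\eta)\,d\mu(\eta').
\]
This integral converges absolutely, because $m$ is bounded, $H,H'\in L^2$ and $g\in L^1(\mu)$. We replace $\xi$ by the variable $\zeta=\xi+\nu\eta+\nu'\eta'$. The argument of $H$ becomes $\zeta-\nu'\eta'$, and that of $H'$ becomes $\zeta-\nu\eta$. Thus $H$ is now grouped with $\eta'$, and $H'$ with $\eta$:
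\[
\Lambda(h,h')=\int\Big(\iint m(\zeta-\nu\eta-\nu'\eta')F_\zeta(\eta)F'_\zeta(\eta')\,d\mu(\eta)\,d\mu(\eta')\Big)d\zeta,
\]
where
\[
F_\zeta(\eta)=g_\nu(\eta)\overline{H'(\zeta-\nu\eta)},\qquad F'_\zeta(\eta')=\overline{g_{\nu'}(\eta')}H(\zeta-\nu'\eta').
\]
The inner integral is at most $M_{\nu,\nu'}(\zeta)\|F_\zeta\|_{L^2(\mu)}\|F_\zeta'\|_{L^2(\mu)}$ in absolute value. By Fubini's and Plancherel's theorems,
\[
\int\|F_\zeta\|_{L^2(\mu)}^2\,d\zeta=\|h'\|_2^2,\qquad\int\|F'_\zeta\|_{L^2(\mu)}^2\,d\zeta=\|h\|_2^2 .
\]
The lemma follows from the Cauchy--Schwarz inequality in $\zeta$.
\end{proof}

\begin{lem}\label{apply}
Let $\nu,\nu'$ be given by Lemma \ref{signs}. If $r$ is small enough, depending only on $\vp_1$ and $\vp_2$, then $M_{\nu,\nu'}(\zeta)\lesssim L_1^{-1/n_1+\epsilon}$, uniformly in $\zeta$ and $L_2$.
\end{lem}

\begin{proof}
Write
\[
\eta=(u,\vp_2(u,w)+\tau,w),\qquad\eta'=(v,\vp_2(v,w')+\tau',w').
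\]
In these coordinates $\mu$ is the product of $\chi(u,w)\,du\,dw$ and the probability measure $L_2\omega(L_2\tau)\,d\tau$. By the Cauchy--Schwarz inequality it suffices to prove a uniform bound for fixed $\tau,\tau'$. These only translate $\zeta_2$, so we may take $\tau=\tau'=0$. Likewise, writing $w=(s,\tilde w)$ and $w'=(t,\tilde w')$, we may fix $\tilde w$ and $\tilde w'$, since they range over a bounded set.

We are left with the operator on $L^2(\R^2)$ whose kernel is
\begin{equation}\label{kernel}
\chi(u,w)^{1/2}\,L_1\psi(L_1\rho)\,\chi(\Xi)\,\chi(v,w')^{1/2},
\end{equation}
where
\begin{align*}
\Xi&=\big(\zeta_2-\nu\vp_2(u,w)-\nu'\vp_2(v,w'),\ \zeta'-\nu w-\nu'w'\big),\\
\rho&=\zeta_1-\nu u-\nu'v-\vp_1(\Xi).
\end{align*}
Regard $\rho$ as a function of $(u,s,v,t)$ with parameter $z=(\zeta,\tilde w,\tilde w')$. At the origin, $\partial_u\rho=-\nu$ and $\partial_v\rho=-\nu'$. By Lemma \ref{signs}, $\rho$ satisfies the hypotheses of Theorem \ref{radon} with $n=n_1$.

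On the support of \eqref{kernel}, the variables $u,v,w,w',\zeta_2,\zeta'$ are $O(r)$, and $\rho=\zeta_1+O(r)$. If $|\zeta_1|\ge Cr$ with $C$ large, then $|\rho|\ge r$ there, and the kernel is $O(L_1^{-1})$. Otherwise all variables are $O(r)$. If $r$ is small, we can then replace $\chi(\Xi)$ by $b=\tilde\chi\cdot\chi(\Xi)$, where $\tilde\chi\in C_c^\infty(\Omega)$ equals $1$ near the origin. The two outer factors in \eqref{kernel} act as bounded multipliers, so Theorem \ref{radon} applies.
\end{proof}

\section{Proof of Theorem \ref{radon}}\label{secradon}

We restrict $(s,t)$ to a rectangle and induct on its area. In this section $\|T\|$ denotes the operator norm on $L^2$. All bounds are uniform in $z$, which we suppress. We take $\Omega\subset[-r,r]^{N+4}$, where $r$ is a new small constant depending only on $\rho$.

We will use H\"ormander's theorem \cite{Hor} in the following form. Let $a\in C_c^\infty(\R^2\times\R^2)$, and let $\Phi$ be real and smooth, with $|\det\partial_x\partial_y\Phi|\ge c>0$ on the support of $a$. Then the operator with kernel $e(\lambda\Phi(x,y))a(x,y)$ has norm at most $C\lambda^{-1}$. The constant depends only on $c$, the size of the support, and bounds for finitely many derivatives of $\Phi$ and $a$.

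\subsection{Preliminary reductions}
Let $\sum_j\Theta(2^j\tau)=1$ be a smooth dyadic partition of unity on $\R\setminus\{0\}$, and put $\widehat{\psi_j}(\tau)=2^j\widehat\psi(2^{-j}\tau)\Theta(\tau)$. Since $\widehat\psi(0)=0$, these functions form a bounded subset of $C_c^\infty$, and they vanish for $j$ less than some $j_0$. We have
\[
L\psi(L\rho)=\sum_{j\ge j_0}2^{-j}\cdot(2^{-j}L)\,\psi_j(2^{-j}L\rho).
\]
The kernel $(2^{-j}L)\psi_j(2^{-j}L\rho)b$ gives an operator of norm $O(1)$ when $2^{-j}L\le1$. Also, $\sum_{j\ge j_0}2^{-j}(2^{-j}L)^{-1/n+\epsilon}\lesssim L^{-1/n+\epsilon}$. It therefore suffices to treat $\widehat\psi$ supported in $|\tau|\simeq1$, with bounds which are uniform on bounded subsets of $C_c^\infty$.

By the implicit function theorem, $\rho$ is a smooth non-vanishing multiple of $\Gamma_{s,t}(u)-v$ near the origin. Here $\Gamma_{s,t}$ is a local diffeomorphism of $\R$ which depends smoothly on $(z,s,t)$. After a linear change of $v$ we may assume that, at $z=0$,
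\begin{equation}\label{Gamma}
\Gamma_{s,t}(u)=u+c_0Q(s,t)+O\big(u^2+|u||(s,t)|+|(s,t)|^{n+1}\big),\qquad c_0\ne0.
\end{equation}
By Fourier inversion and a rescaling of $\tau$, the kernel of $T$ is
\begin{equation}\label{FIO}
L\int e\big(L\tau(\Gamma_{s,t}(u)-v)\big)\,a(u,s,v,t,\tau)\,d\tau.
\end{equation}
The amplitude $a$ is smooth, has bounded support on which $|\tau|\simeq1$, and has uniformly bounded derivatives.

For a rectangle $\Delta=I\times J\subset[-r,r]^2$, let $T_\Delta$ be the operator whose kernel is \eqref{FIO} times $1_I(s)1_J(t)$. For fixed $s$ and $t$, the kernel \eqref{FIO} is bounded on $L^2(\R)$ by Schur's test. Hence
\begin{equation}\label{area}
\|T_\Delta\|\lesssim|\Delta|^{1/2}.
\end{equation}

\subsection{Coordinates adapted to a rectangle}
Let $(s_0,t_0)$ be the center of $\Delta$. We replace $u$ and $v$ by
\[
X=\Gamma_{s,t_0}(u),\qquad Y=\Gamma_{s_0,t_0}\circ\Gamma_{s_0,t}^{-1}(v).
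\]
The first change involves only $(u,s)$, and the second only $(v,t)$. Define $F$ by
\[
X+F(X,s,t)=\Gamma_{s_0,t_0}\circ\Gamma_{s_0,t}^{-1}\circ\Gamma_{s,t}\circ\Gamma_{s,t_0}^{-1}(X).
\]
By the fundamental theorem of calculus, $X+F-Y$ is a smooth non-vanishing multiple of $\Gamma_{s,t}(u)-v$. So, after composing with unitary maps which preserve $s$ and $t$, the kernel \eqref{FIO} becomes
\begin{equation}\label{FIO2}
L\int e\big(L\tau(X+F(X,s,t)-Y)\big)\,a_\Delta(X,s,Y,t,\tau)\,d\tau,
\end{equation}
where $a_\Delta$ has the same properties as $a$, uniformly in $\Delta$. On its support, $X,Y=O(r)$.

The function $F$ is smooth in $(z,s_0,t_0,X,s,t)$, and
\begin{equation}\label{axes}
F(X,s_0,t)=F(X,s,t_0)=0.
\end{equation}
When $z=0$ and $s_0=t_0=0$, \eqref{Gamma} gives
\[
F(0,s,t)=c_0\big(Q(s,t)-Q(s,0)-Q(0,t)\big)+O(|(s,t)|^{n+1}).
\]
Let $s^it^j$ and $s^jt^i$ be mixed monomials of $Q$, so that $i+j=n$. By continuity we can fix $r$ so small that
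\begin{equation}\label{type}
|\partial_s^i\partial_t^jF(X,s_0,t_0)|\gtrsim1,\qquad|\partial_s^j\partial_t^iF(X,s_0,t_0)|\gtrsim1
\end{equation}
for all $z$ and $\Delta$ under consideration, and all $X$ in a fixed open interval containing the relevant values of $X$ and $Y$ in its middle third.

\subsection{The inductive step}
Fix $0<\delta<1/10$. Implicit constants may now depend on $\delta$. On rectangles with sides at most $L^{-\delta}$, the function $F$ can be replaced by a Taylor polynomial of degree about $1/\delta$. This device is used in \cite{GHI} and in \cite[Section 2]{GO}.

\begin{lem}\label{step}
There is a constant $C_*\ge2$, depending on $\delta$, such that the following holds for every integer $K\ge2$. If $L$ is large in terms of $\delta$ and $K$, and the sides of $\Delta$ are at most $L^{-\delta}$, then
\[
\|T_\Delta\|\le C_{\delta,K}L^{-1/n+\delta}+C_*\max_{\Delta'}\|T_{\Delta'}\|.
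\]
Here $\Delta'$ runs over the $2K$ rectangles obtained by cutting either $I$ or $J$ into $K$ equal parts.
\end{lem}

\begin{proof}
Let $\alpha=|I|$ and $\beta=|J|$. By \eqref{area} we may assume that
\begin{equation}\label{large}
\alpha\beta\ge L^{-2/n+\delta}.
\end{equation}
Put $\tilde F(X,\bar s,\bar t)=F(X,s_0+\alpha\bar s,t_0+\beta\bar t)$ for $|\bar s|,|\bar t|\le1$. By \eqref{axes}, $F$ is $(s-s_0)(t-t_0)$ times a function with bounded derivatives. So $\tilde F$ and all its derivatives are $O(\alpha\beta)$.

Let $D=n+\lceil10/\delta\rceil$, and let $q_X$ be the Taylor polynomial of degree $D$ of $\tilde F(X,\cdot,\cdot)$ at the origin. Then $\tilde F-q_X$ and all its derivatives in $(\bar s,\bar t)$ are $O(L^{-10})$. Put $\ell(X):=\|q_X\|$. This function is $O(\alpha\beta)$, and it is Lipschitz with constant $O(\alpha\beta)=O(L^{-2\delta})$. By \eqref{type} and \eqref{large},
\begin{equation}\label{lower}
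\ell(X)\gtrsim\max(\alpha^i\beta^j,\alpha^j\beta^i)\ge(\alpha\beta)^{n/2}\ge L^{-1+\delta}.
\end{equation}
This is the step which requires both monomials.

\subsubsection*{Step 1. Localization in $X$}
Cover the range of $X$ by consecutive intervals $\iota_l=[X_l,X_l+\ell_l)$, where $\ell_l=\ell(X_l)$. For $X\in\iota_l$ and $(s,t)\in\Delta$ we have $\ell(X)\simeq\ell_l$, and hence $|F|\le C_1\ell_l$ for some $C_1$ depending only on $D$. Let
\[
\iota_l^*=\{Y:|Y-X_l|\le(C_1+2)\ell_l\}.
\]
If $Y\in\iota_l^*$, then $\ell_l\simeq\ell(Y)$. Since the $\iota_l$ are disjoint, the $\iota_l^*$ have bounded overlap. If $X\in\iota_l$ and $Y\notin\iota_l^*$, then $L|X+F-Y|\ge L\ell_l\gtrsim L^\delta$, and integration by parts in $\tau$ shows that \eqref{FIO2} is $O(L^{-10})$. Therefore
\begin{equation}\label{blocks}
\|T_\Delta\|\lesssim\max_l\|T^l\|+L^{-10},
\end{equation}
where $T^l$ is the part of $T_\Delta$ with $X\in\iota_l$ and $Y\in\iota_l^*$. The implicit constant does not depend on $K$.

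Fix $l$. Substitute $X=X_l+\ell_lx$ and $Y=X_l+\ell_ly$, and use the variables $\bar s,\bar t$. Then $T^l$ is unitarily equivalent to $(\alpha\beta)^{1/2}$ times the operator with kernel
\begin{equation}\label{FIO3}
\lambda\int e\big(\lambda\tau(x+G(x,\bar s,\bar t)-y)\big)\,\tilde a(x,\bar s,y,\bar t,\tau)\,d\tau,\qquad\lambda:=L\ell_l,
\end{equation}
restricted to $0\le x<1$, $|y|\le C_1+2$ and $(\bar s,\bar t)\in[-\frac12,\frac12]^2$. Here $\tilde a$ has bounded derivatives, and
\[
G(x,\bar s,\bar t)=\ell_l^{-1}\tilde F(X_l+\ell_lx,\bar s,\bar t).
\]
Put $q:=q_{X_l}/\ell_l$, so that $\|q\|=1$. All derivatives of $\partial_xG=\partial_X\tilde F$ are $O(\alpha\beta)$, and all derivatives of $G(0,\cdot,\cdot)-q$ are $O(L^{-9})$. Hence
\begin{equation}\label{Gq}
G-q\text{ and all its derivatives are }O(L^{-\delta})\quad\text{for }|x|\le2,\ |\bar s|,|\bar t|\le1.
\end{equation}
By \eqref{axes}, $q$ contains only mixed monomials. So $H:=\partial_{\bar s}\partial_{\bar t}q$ satisfies $1\le\|H\|\le D^2$. We apply Lemma \ref{squares} to $H$, and split $T^l$ according to the square which contains $(\bar s,\bar t)$.

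\subsubsection*{Step 2. The squares of $\mc G$}
Fix such a square. We insert in $\tilde a$ smooth cutoffs in $x$ and $y$, and a smooth cutoff to a neighborhood of the square on which $|H|\ge c_{D,K}/2$. The sharp cutoffs can then be dropped, since each is a function of $(x,\bar s)$ or of $(y,\bar t)$. Expanding the amplitude in a Fourier series in $y$, with rapidly decreasing coefficients, we may assume that it does not depend on $y$. The operator \eqref{FIO3} then maps $f$ to
\[
\lambda\iint e\big(\lambda\tau(x+G(x,\bar s,\bar t))\big)\,\tilde a(x,\bar s,\bar t,\tau)\,\widehat f(\lambda\tau,\bar t)\,d\tau\,d\bar t,
\]
where the Fourier transform is taken in the first variable. The mixed Hessian of the phase $\tau(x+G)$, with respect to $(x,\bar s)$ and $(\tau,\bar t)$, has determinant
\[
\tau\big((1+G_x)G_{\bar s\bar t}-G_{\bar s}G_{x\bar t}\big)=\tau H+O(L^{-\delta})
\]
by \eqref{Gq}. For large $L$ it is bounded away from zero in terms of $D$ and $K$. The function $\widehat f(\lambda\tau,\bar t)$ has $L^2$ norm $\lambda^{-1/2}\|f\|_2$. By H\"ormander's theorem, our operator has norm at most $C_{\delta,K}\lambda^{-1/2}$.

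There are at most $K^2$ squares. By \eqref{lower} and \eqref{large}, the total contribution of $\mc G$ to $\|T^l\|$ is at most
\[
C_{\delta,K}(\alpha\beta)^{1/2}(L\ell_l)^{-1/2}\le C_{\delta,K}(\alpha\beta)^{-(n-2)/4}L^{-1/2}\le C_{\delta,K}L^{-1/n},
\]
where the constant changes from one occurrence to the next.

\subsubsection*{Step 3. The squares of $\mc B_1$ and $\mc B_2$}
Split $\mc B_1$ into at most $C_D$ families, each with at most one square in every column. Let $J_1,\dots,J_K$ be the $K$ equal parts of $J$. In the variables $(s,t)$, the union of the squares of one family has the form
\[
\bigcup_{\iota=1}^K I^{(\iota)}\times J_\iota,
\]
where the sets $I^{(\iota)}\subset I$ are pairwise disjoint up to null sets. The corresponding part of $T^l$ is thus block diagonal. Its $\iota$-th block is obtained from $T_{I\times J_\iota}$, written in the coordinates \eqref{FIO2}, by multiplying on both sides by characteristic functions. So its norm is at most $\max_\iota\|T_{I\times J_\iota}\|$. The class $\mc B_2$ is treated in the same way, with $I$ cut instead of $J$. Together the two classes contribute at most $2C_D\max_{\Delta'}\|T_{\Delta'}\|$ to $\|T^l\|$.

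Combining Steps 2 and 3 with \eqref{blocks} proves the lemma, with $C_*$ independent of $K$.
\end{proof}

\subsection{Conclusion of the proof}
Choose $K$ with $K^\delta\ge C_*$. For bounded $L$ the theorem follows from \eqref{area}, so let $L$ be large. Let $\mc N_j$ be the supremum of $\|T_\Delta\|$ over all rectangles $\Delta\subset[-r,r]^2$ with sides at most $L^{-\delta}$ and area at most $K^{-j}$. By Lemma \ref{step},
\[
\mc N_j\le C_{\delta,K}L^{-1/n+\delta}+C_*\mc N_{j+1}.
\]
Let $j_1$ be the least integer with $K^{j_1}\ge L$. Then $\mc N_{j_1}\lesssim L^{-1/2}\le L^{-1/n}$ by \eqref{area}, and $C_*^{j_1}\le(KL)^\delta$. Iterating, we find that $\mc N_0\lesssim L^{-1/n+2\delta}$. Finally, $T$ is a sum of $O(L^{2\delta})$ operators $T_\Delta$ with sides at most $L^{-\delta}$, so
\[
\|T\|\lesssim L^{-1/n+4\delta}.
\]
Since $\delta$ is arbitrarily small and $r$ does not depend on it, Theorem \ref{radon} follows. \qed

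\end{document}
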